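\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\he}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathfrak w}
\newcommand{\vv}{\mathfrak v}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ad}{\operatorname{Ad}}
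\newcommand{\Hom}{\operatorname{Hom}}

\title[Intrinsic graphs over Carnot subgroups]{The intrinsic Rademacher--Stepanov Theorem over Carnot subgroups holds for small Lipschitz constants and can fail for large ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G=\W\V$ be any splitting of a Carnot group in which $\W$ is generated by its first layer. We prove that maps from $\W$ to $\V$ are intrinsically differentiable almost everywhere on the set where their pointwise intrinsic Lipschitz constant is small. The hypothesis on $\W$ is necessary, up to adding a line to the target. Smallness cannot be removed, even if every complement of $\V$ is generated by its first layer.
\end{abstract}

\maketitle

\section{Introduction}

By Rademacher's theorem, Lipschitz maps between Euclidean spaces are differentiable almost everywhere. Stepanov \cite{St} showed that a pointwise bound suffices: an arbitrary map $f$ is differentiable at almost every point $a$ such that
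\[
\limsup_{x\to a}\frac{|f(x)-f(a)|}{|x-a|}<+\infty .
\]
Both results hold for maps between Carnot groups, by the work of Pansu \cite{Pa} and Vodop'yanov \cite{Vo}.

Inside a Carnot group $\G$, the role of Lipschitz submanifolds is played by the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSSC06,FS}. These are graphs of maps $\phi:\W\to\V$, where $\G=\W\V$ is a splitting into homogeneous subgroups, and they are defined by a cone condition. Their almost everywhere differentiability is known when $\V$ is normal \cite{AM} and for all splittings of Heisenberg groups \cite{FSSC11,Vi}. It is also known in codimension one for groups of step two and for some further classes \cite{FMS,LDM}. Di Marco, Pinamonti, Vittone and Zambanini \cite{DPVZ} deduced a Stepanov theorem in Heisenberg groups, and they single out the Rademacher problem for general splittings as the main open question of the subject.

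Some hypothesis is needed. Julia, Nicolussi Golo and Vittone \cite{JNV} found nowhere differentiable intrinsic Lipschitz graphs, for instance in $\he^1\times\R$. Their domain $\W$, unlike the domain in Pansu's theorem, is not generated by its first layer. We call $\W$ a \emph{Carnot subgroup} when it is so generated. Our first result shows that this is the relevant hypothesis for small Lipschitz constants. The definitions are recalled in Section \ref{sec2}.

\begin{teo}\label{main1}
Let $\G=\W\V$ be a splitting of a Carnot group.
\begin{enumerate}[label=(\roman*)]
\item If $\W$ is a Carnot subgroup, there is $\ve_0>0$ such that every map $\phi:A\subseteq\W\to\V$ is intrinsically differentiable at almost every point of $\{w\in A:\lip(\phi,w)<\ve_0\}$.
\item If $\W$ is not a Carnot subgroup, then for every $\ve>0$ there is a nowhere differentiable intrinsic $\ve$-Lipschitz map $\W\to\V\times\R$, for the splitting $\G\times\R=\W(\V\times\R)$.
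\end{enumerate}
\end{teo}

In (i) the step, the codimension and the set $A$ are arbitrary, and neither subgroup needs to be normal or horizontal. Part (ii) is a variant of the construction in \cite{JNV}. Together they say that Rademacher's theorem holds for small Lipschitz maps $\W\to\V\times\R$ exactly when $\W$ is a Carnot subgroup.

If $\G$ is the direct product of $\W$ and $\V$, a dilation of the target makes any Lipschitz constant small, and (i) reduces to the theorems of Pansu and Vodop'yanov. In general no such dilation exists. The class of all intrinsic Lipschitz graphs depends only on $\V$, so one would expect smallness to be superfluous when \emph{every} complement of $\V$ is a Carnot subgroup. This is false.

\begin{teo}\label{main2}
There is a splitting $\G=\W\V$ of a Carnot group of step two, with $\V$ horizontal, such that:
\begin{enumerate}[label=(\roman*)]
\item every complement of $\V$ is a Carnot subgroup;
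\item some intrinsic Lipschitz map $\phi:\W\to\V$ fails to be intrinsically differentiable at each point of a set of positive measure.
\end{enumerate}
\end{teo}

In this group Rademacher's theorem holds near every complement of $\V$, by Theorem \ref{main1}, and yet it fails globally. We do not characterize the splittings for which it holds with all Lipschitz constants. Nor do we decide what happens for a fixed target $\V$ when $\W$ is not Carnot; both behaviours occur in that case \cite{Vi,JNV}.

The two proofs rest on one observation, and they use neither sets of finite perimeter nor currents. When a graph is smoothed at dyadic scales, its horizontal slope changes from one scale to the next by a term of mean zero plus a drift. The drift is quadratic in the deviation from flatness. If $\W$ is Carnot, the terms of mean zero control this deviation. For small slopes the drift can then be absorbed, and we obtain a square function estimate in the spirit of Dorronsoro's theorem \cite{Do}; see \cite{FO,CLY} for such estimates in Heisenberg groups. For large slopes the drift may prevail and keep the slope oscillating in a bounded region forever. The smoothing is modelled on Reifenberg-type constructions \cite{DT}. The counterexample superposes oscillations at separated scales, as in \cite{MS,NY}.

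\section{Notation and preliminary results}\label{sec2}

Let $\G$ be a Carnot group with Lie algebra $\g=\bigoplus_i\g_i$ and dilations $\delta_r$. We identify $\G$ with $\g$ through the exponential map. We fix a Euclidean norm $|\cdot|$ making the layers orthogonal and a left invariant homogeneous distance $d$, and we set $\|p\|=d(0,p)$. On bounded sets $|p|\le C\|p\|$.

Homogeneous subgroups $\W,\V$ are graded subalgebras, which we denote by $\w=\bigoplus\w_i$ and $\vv=\bigoplus\vv_i$ when we use their linear structure. If $\g=\w\oplus\vv$, we call $\W$ a \emph{complement} of $\V$ and $\G=\W\V$ a \emph{splitting}. The linear projections are $\pr_\w$ and $\pr_\vv$.

We use the following standard facts \cite[Section 2]{FS}. Each $p\in\G$ is uniquely a product $p_\W p_\V$. The two factors are polynomial in $p$ and commute with dilations, and $\|p\|$ is comparable to $\|p_\W\|+\|p_\V\|$. Put $\pi(p)=p_\W$. The maps $w\mapsto\pi(pw)$ define an action of $\G$ on $\W$ which preserves the Haar measure $\mu$ of $\W$. We write $Q$ for the homogeneous dimension of $\W$.

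\begin{defi}
Let $\K_L=\{p:\|p_\V\|\le L\|p_\W\|\}$. A map $\phi:A\subseteq\W\to\V$ is \emph{intrinsic $L$-Lipschitz} if $p^{-1}q\in\K_L$ for all $p,q$ in $\gr_\phi=\{w\phi(w):w\in A\}$.

Let $p=w\phi(w)$. We denote by $\lip(\phi,w)$ the infimum of the numbers $L$ such that $p^{-1}q\in\K_L$ for all $q\in\gr_\phi$ with $\pi(q)$ close enough to $w$. The map $\phi$ is \emph{intrinsically differentiable} at $w$ if there is a complement $\T$ of $\V$ such that
\[
d(p^{-1}q,\T)=o(d(p,q))\qquad\text{as }q\in\gr_\phi,\ \pi(q)\to w .
\]
\end{defi}

This is the usual notion, with $\T$ the graph of the intrinsic differential. Indeed, $d(\cdot,\T)$ is comparable to the norm of the $\V$-factor in the splitting $\T\V$.

\begin{defi}
A \emph{section} is a map $\Phi(w)=w\phi(w)$ with $\phi$ valued in $\V$. A pair $B=(p,r)\in\G\times(0,\infty)$ defines the \emph{chart} $\kappa_B(w)=\pi(p\,\delta_rw)$ of $\W$, which multiplies $\mu$ by $r^Q$. We put
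\[
U_t=\{w\in\W:\|w\|<t\},\qquad B(t)=\kappa_B(U_t).
\]
In the chart $B$, a section $\Phi$ becomes the section $\delta_{1/r}(p^{-1}\,\Phi\circ\kappa_B)$, which we write as $w\mapsto w\phi^B(w)$. The quotient $h=\Phi^{-1}\Phi'$ of two sections becomes $\delta_{1/r}h\circ\kappa_B$. Any other function $f$ becomes $f^B=f\circ\kappa_B$.
\end{defi}

For $S\in\Hom(\w,\vv)$, let $P_S=\pr_\vv-S\pr_\w$ be the projection onto $\vv$ along the graph of $S$, and set
\[
\Delta_S(Y,Y')=P_S[Y+SY,Y'+SY'],\qquad Y,Y'\in\w .
\]
The graph of $S$ is a subalgebra if and only if $\Delta_S=0$. We call $S$ \emph{graded} if $S\w_i\subseteq\vv_i$ for all $i$.

For a smooth section $\Phi$, the $\g$-valued form $\vartheta=\Phi^{-1}d\Phi$ equals $\Ad_{\phi^{-1}}(w^{-1}dw)+\phi^{-1}d\phi$. For $Y\in\w$, let $D_Y$ be the vector field on $\W$ whose left translate from $w$ to the origin is $\pr_\w\Ad_{\phi(w)}Y$. Then
\[
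\vartheta(D_Y)=Y+SY
\]
for a function $S=S_\Phi$ with values in $\Hom(\w,\vv)$, the \emph{slope} of $\Phi$. Its block $a=a_\Phi\in\Hom(\w_1,\vv_1)$ is the \emph{horizontal slope}. In the chart $(p,r)$ the slope is $\delta_{1/r}S\delta_r$, and the field associated with $Y$ corresponds to $D_{\delta_rY}$. In particular $a$ does not depend on the chart.

\begin{lemma}\label{calc}
Let $\Phi$ be a smooth section with slope $S$.
\begin{enumerate}[label=(\roman*)]
\item $D_Y(SY')-D_{Y'}(SY)+\Delta_S(Y,Y')=0$.
\item $\dv_\mu D_Y$ is a polynomial in $S$ which vanishes when $S$ is graded.
\item Let $\Phi'=\Phi u$ be another smooth section, with slope $S'$. If $Y,S,S',u$ are bounded, then
\[
(S'-S)Y=D_Yu+P_{S'}[Y+SY,u]+O(|u|^2+|D_Yu|^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate the Maurer--Cartan equation for $\vartheta$ on $D_Y,D_{Y'}$. Applying $P_S$ gives (i). Applying $\pr_\w$ gives $[D_Y,D_{Y'}]=D_{cY'}$ at each point, where $cY'=\pr_\w[Y+SY,Y'+SY']$. The frame $(D_Y)$ has constant volume, because $\Ad_\phi$ is unipotent on $\g/\vv$. Hence $\dv D_Y=-\operatorname{tr}c$, and $c$ is nilpotent when $S$ is graded. This proves (ii). For (iii), evaluate $\vartheta'=\Ad_{u^{-1}}\vartheta+u^{-1}du$ on $D_Y$ and use $P_{S'}\vartheta'=0$.
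\end{proof}

The complements of $\V$ may form a singular variety. For this reason we also compare graphs with planes that are only approximately subgroups.

\begin{lemma}\label{models}
Let $g\in\G$ and let $M\in\Hom(\w,\vv)$ be graded. Then $g\cdot\{Y+MY:Y\in\w\}$ is the image of a section $\Sigma_{g,M}(w)=w\,\ell_{g,M}(w)$, called a \emph{model}, and $\ell_{g,M}(w)$ is polynomial in $(g,M,w)$. A change of chart turns a model into a model with the same $M$. If $v\in\V$, then $\ell_{v,M}(0)=v$, the slope of $\Sigma_{v,M}$ at $0$ is $M$, and for bounded $v,M$
\begin{equation}\label{modelslope}
\|S_{\Sigma_{v,M}}-M\|_{C^3(U_9)}\le C|\Delta_M| .
\end{equation}
\end{lemma}

\begin{proof}
The $i$-th layer of $\pi(g\cdot(Y+MY))$ is $Y_i$ plus a polynomial in $g,M,Y_1,\dots,Y_{i-1}$. So this map of $Y$ has a polynomial inverse, and all claims but \eqref{modelslope} follow.

For $z$ in the graph of $M$, the form $\vartheta$ at the point $vz$ is $\sum_k(-\operatorname{ad}z)^k\,dz/(k+1)!$. By induction on $k$, the image of each term under $P_M$ is linear in $\Delta_M$, with coefficients polynomial in $z$ and $M$. Since $P_M\vartheta(D_Y)=(S-M)Y$, we obtain \eqref{modelslope}.
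\end{proof}

\section{Proof of Stepanov Theorem over Carnot subgroups}

In this section $K\subset\G$ is a nonempty compact set with
\begin{equation}\label{cone}
\operatorname{diam}K\le1,\qquad p^{-1}q\in\K_\ve\quad\text{for all }p,q\in K,
\end{equation}
where $\ve>0$ is small. The constants $C$ depend only on the splitting and on the norms.

\subsection{Smooth approximation at dyadic scales}

\begin{lemma}\label{charts}
\begin{enumerate}[label=(\roman*)]
\item If $p,p'\in K$, $w,w'\in\W$ and $\pi(pw)=\pi(p'w')$, then $d(p,p')\le C(\|w\|+\|w'\|)$.
\item There is a Borel section $\Phi$ over $\W$ whose image contains $K$ and such that $|\phi^B|\le C\ve$ on $U_9$ for all $B\in K\times(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, after rescaling we find $g_k\in\K_1$ with $\|g_k\|=1$, and $w_k,w_k'\to0$, such that $w_k=\pi(g_kw_k')$. A limit of $(g_k)$ is a nonzero point of $\K_1\cap\V$, which is impossible.

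For $x\in\W$ choose, in a Borel way, a point $p'\in K$ minimizing $\|\pi(p'^{-1}x)\|$, and set $\Phi(x)=p'\pi(p'^{-1}x)$. The image of $\Phi$ contains $K$. Let $B=(p,r)$ and $x=\kappa_B(w)$ with $w\in U_9$. Then $\Phi(x)=p'\delta_rw'$ with $\|w'\|\le\|w\|$, so $d(p,p')\le Cr$ by (i). Write $\delta_{1/r}(p^{-1}p')=w_0v_0$. Then $\phi^B(w)=(w_0v_0w')_\V$, which is $O(|v_0|)=O(\ve)$.
\end{proof}

Let $B=(p,r)$ and $B'=(p',r')$ be centred on $K$, with $r'\le r$ and $d(p,p')\le Cr$. With $w_0,v_0$ as above,
\begin{equation}\label{trans}
\kappa_B^{-1}\kappa_{B'}(w)=w_0\,\pi(v_0\,\delta_{r'/r}w),\qquad\|v_0\|\le\ve\|w_0\|\le C\ve .
\end{equation}
This map has bounded derivatives on bounded sets, and it sends $U_9$ to a set of Euclidean diameter at most $Cr'/r$. If $r/r'$ is bounded, it tends to $w\mapsto w_0\delta_{r'/r}w$ as $\ve\to0$, and the inverses converge as well. Thus, for small $\ve$, the sets $B(t)$ of comparable sizes satisfy the inclusions that the triangle inequality gives, with a fixed margin, for balls of centre $p$ and radius $tr$. We use this without further comment.

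Put $r_j=2^{-j}$ for $j\ge0$. Let $\B_j$ consist of the pairs $(p,r_j)$, with $p$ in a maximal $r_j$-separated subset of $K$. Write $B\sim B'$ if $B(9)\cap B'(9)\ne\emptyset$. The sets $B(1/3)$, $B\in\B_j$, are disjoint. Comparing measures gives $\#\B_j\le Cr_j^{-Q}$ and, for $B\in\B_j$,
\begin{equation}\label{count}
\#\{B'\in\B_i:B'\sim B\}\le C\max\{1,2^{(i-j)Q}\}.
\end{equation}
Each $B\in\B_j$ with $j\ge1$ has a \emph{parent} $\hat B\in\B_{j-1}$ such that $B(5)\subset\hat B(4)$ and $B(9)\subset\hat B(6)$.

For $B\in\B_j$ define
\[
\beta_B=\min\big\{\|\phi^B-\ell_{v,M}\|_{L^2(U_7)}+|\Delta_M|:\ v\in\V,\ M\text{ graded}\big\}.
\]
Let $(v_B,M_B)$ be a minimizer, and let $\Sigma_B$ be the section which equals $\Sigma_{v_B,M_B}$ in the chart $B$. Since $\ell_{0,0}=0$, Lemmas \ref{models} and \ref{charts} give $\beta_B+|v_B|+|M_B|\le C\ve$. Set $\gamma_B=\ve$ if $j=0$, and otherwise
\[
\gamma_B=\sum\{\beta_{B'}:B'\in\B_{j-1}\cup\B_j,\ B'\sim B\}\le C\ve .
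\]

Let $O_j=\bigcup_{B\in\B_j}B(5)$; these sets decrease with $j$. Fix $\theta\in C_c^\infty(U_6)$ and $\chi\in C_c^\infty(U_5)$, with values in $[0,1]$ and equal to $1$ on $U_5$ and on $U_4$ respectively. Normalizing the functions $\theta\circ\kappa_B^{-1}$ gives a partition of unity $(\theta_B)_{B\in\B_j}$ on $O_j$. The cutoff
\[
\chi_j=1-\prod_{B\in\B_j}(1-\chi\circ\kappa_B^{-1})\in C_c^\infty(O_j)
\]
equals $1$ on $O_{j+1}$, and in particular on $\pi(K)$. We define a smooth section $\Phi_j$ over $O_j$ by the equation
\[
\sum_{B\in\B_j}\theta_B\,\big(\Phi_j^{-1}\Sigma_B\big)=0\qquad\text{in }\vv .
\]
This equation can be solved uniquely, one layer at a time, and the solution is polynomial in the data. It keeps its form in every chart. Let $S_j$ and $a_j$ be the slope and the horizontal slope of $\Phi_j$.

\begin{lemma}\label{glue}
Let $B\in\B_j$ and $i\in\{j-1,j\}$, $i\ge0$. In the chart $B$ we have
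\[
\|\Sigma_B^{-1}\Phi_i\|_{C^3}+\|S_i-M_B\|_{C^2}\le C\gamma_B\qquad\text{on }\kappa_B^{-1}(B(6)\cap O_j).
\]
Moreover $\|\Sigma_B^{-1}\Sigma_{B'}\|_{C^3(U_9)}\le C\gamma_B$ if $B'\in\B_i$ and $B(6)\cap B'(6)\neq\emptyset$.
\end{lemma}

\begin{proof}
For such a $B'$, the set $\kappa_B^{-1}(B(7)\cap B'(7))$ contains a ball of radius $1/2$. On this ball both models are within $C\gamma_B$ of $\Phi$ in $L^2$. They are polynomials of bounded degree, so they are within $C\gamma_B$ of each other in $C^3(U_9)$. Next, $\Sigma_B^{-1}\Phi_i$ is a polynomial in the functions $\theta_{B'}$ and $\Sigma_B^{-1}\Sigma_{B'}$, and it vanishes when the latter do. This gives the $C^3$ bound. The bound on the slope follows from \eqref{modelslope}.
\end{proof}

\subsection{A square function estimate}

Set $f_0=\chi_0a_0$ and $f_j=\chi_j(a_j-a_{j-1})$ for $j\ge1$. Since the cutoffs are nested, the sums $\bar a_J=\sum_{j\le J}f_j$ satisfy $|\bar a_J|\le C\ve$, and $\bar a_J=a_J$ where $\chi_J=1$.

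For $j\ge1$ write $\Phi_{j-1}=\Phi_ju_j$ on $O_j$. Let $\bar u_j$ be the first layer of $u_j$, and let $D_X$ be the fields of $\Phi_j$. We split $f_j=n_j+\rho_j$ by setting $n_0=0$ and
\[
n_jX=-\dv(\chi_j\bar u_jD_X),\qquad X\in\w_1 .
\]
This expression does not depend on the chart. Let $T_0=O_0$ and $T_j=\{0<\chi_j<1\}$ for $j\ge1$. The sets $T_j$, $j\ge 1$, are disjoint subsets of $O_0$.

A \emph{$B$-bump of size $\gamma$} is a smooth function $f$ such that $f^B$ is supported in $U_9$ and $\|f^B\|_{C^1}\le C\gamma$.

\begin{lemma}\label{drift}
Both $n_j$ and $\rho_j$ are sums over $B\in\B_j$ of $B$-bumps of size $\gamma_B$. The bumps forming $n_j$ have mean zero. Moreover,
\begin{equation}\label{quad}
|\rho_j|\le C\gamma_B^2+C\ve\mathbf 1_{T_j}\qquad\text{on }B(5).
\end{equation}
\end{lemma}

\begin{proof}
For $j=0$ this follows from $|M_B|\le C\ve$ and Lemma \ref{glue}. For $j\ge1$ take the bumps $-\dv(\theta_B\chi_j\bar u_jD_X)$ and $\theta_B\rho_j$, and use Lemma \ref{glue}.

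To prove \eqref{quad}, work in the chart $B$. There $u_j=O(\gamma_B)$ in $C^3$, and both $S_j$ and $S_{j-1}$ are within $C\gamma_B$ of the graded map $M_B$. Since $P_{M_B}$ maps $[\g,\g]$ into the layers of degree at least two, the first layer of Lemma \ref{calc}(iii) reads
\[
(a_{j-1}-a_j)X=D_X\bar u_j+O(\gamma_B^2).
\]
Also $\dv D_X=O(\gamma_B)$ by Lemma \ref{calc}(ii). Therefore $\rho_jX=\bar u_jD_X\chi_j+O(\gamma_B^2)$, and $D_X\chi_j$ vanishes outside $T_j$.
\end{proof}

By \eqref{trans}, a $B$-bump of size $\gamma$ with $B\in\B_i$ oscillates by at most $C2^{i-j}\gamma$ on $B'(9)$, for $B'\in\B_j$ and $j\ge i$. Let $F$ be a sum of bumps of sizes $(s_B)_{B\in\B_i}$, and let $F'$ be a sum of bumps of mean zero and sizes $(t_B)_{B\in\B_j}$. Then \eqref{count} and the Cauchy--Schwarz inequality give
\begin{equation}\label{orth}
\Big|\int\langle F,F'\rangle\,d\mu\Big|\le C2^{i-j}\Big(\sum_{\B_i}s_B^2r_i^Q\Big)^{1/2}\Big(\sum_{\B_j}t_B^2r_j^Q\Big)^{1/2},\qquad i\le j .
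\end{equation}

Fix $J$ and set
\[
z_j^2=\sum_{B\in\B_j}\gamma_B^2r_j^Q,\qquad Z=\sum_{j\le J}z_j^2\ge\ve^2,\qquad N_J=\sum_{j\le J}n_j .
\]
The estimate \eqref{orth} alone gives $\|N_J\|_2^2\le CZ$. The smallness of the slope gives much more.

\begin{lemma}\label{energy}
$\|N_J\|_2^2\le C\ve^{1/2}(Z+Z^{3/4})$.
\end{lemma}

\begin{proof}
Put $R_j=\bar a_j-N_j=\sum_{i\le j}\rho_i$, with $\bar a_{-1}=R_{-1}=0$. Telescoping $|\bar a_j|^2$ and $|N_j|^2$ gives
\[
|N_J|^2=|\bar a_J|^2-\sum_{j\le J}\langle\bar a_j+\bar a_{j-1},\rho_j\rangle-\sum_{j\le J}\langle R_j+R_{j-1},n_j\rangle .
\]
By \eqref{quad}, the first two terms have integrals $O(\ve^2+\ve Z)$. Let $t_i=\mu(T_i)^{1/2}$, so that $\sum t_i^2\le C$. From \eqref{orth} and \eqref{quad} we get, for $i\le j$,
\[
\Big|\int\langle\rho_i,n_j\rangle\Big|\le C\min\{2^{i-j}z_i,\ \ve(z_i+t_i)\}\,z_j\le C\ve^{1/2}2^{(i-j)/2}\big(z_i+\sqrt{z_it_i}\,\big)z_j .
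\]
Summing over $i\le j\le J$ and using $Z\ge\ve^2$ proves the lemma.
\end{proof}

For $B\in\B_j$ define
\[
\Gamma_{B,i}^2=\min\{1,2^{(j-i)Q}\}\sum_{B'\in\B_i,\,B'\sim B}\gamma_{B'}^2,\qquad\Lambda_B=\sum_{i\le J}2^{-|i-j|/2}\,\Gamma_{B,i}.
\]
By \eqref{count} and Young's inequality,
\begin{equation}\label{sumLambda}
\sum_{j\le J}\sum_{B\in\B_j}\Lambda_B^2r_j^Q\le CZ .
\end{equation}
For $\zeta\in C_c^\infty(U_9)$, the oscillation bound for bumps gives
\begin{equation}\label{tails}
\operatorname*{osc}_{B(9)}n_i+\operatorname*{osc}_{B(9)}\rho_i\le C2^{i-j}\Gamma_{B,i}\quad(i\le j),\qquad\Big|\int n_i^B\zeta\Big|\le C_\zeta2^{j-i}\Gamma_{B,i}\quad(i\ge j).
\end{equation}

From now on $\W$ is a Carnot subgroup. Fix a dense sequence $(\zeta_l)$ in the space of functions in $C_c^\infty(U_8)$ with mean zero. The next proposition says that $N_J$ detects any failure of flatness.

\begin{pro}\label{local}
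For every $\eta>0$ there is $m\ge2$ with the following property. If $\ve\le1/m$, $m\le j\le J-m$, $B\in\B_j$ and $\chi_{j+m}=1$ on $B(8)$, then
\[
\beta_B\le m\sum_{l\le m}\Big|\int N_J^B\zeta_l\Big|+\eta\Lambda_B .
\]
\end{pro}

\begin{proof}
Suppose that there is a counterexample for every $m$. We work in its chart $B$ and drop the dependence on $m$ from the notation. All limits are taken along a subsequence of $m\to\infty$. Write $\Lambda=\Lambda_B$, $\Sigma=\Sigma_B$, $v=v_B$ and $M=M_B$. We have $0<\beta_B\le\Lambda\le C\ve$, so
\begin{equation}\label{vanish}
\Lambda,\,v,\,M\to0,\qquad\Lambda^{-1}\int N_J^B\zeta_l\to0\quad\text{for every }l .
\end{equation}

\emph{Step 1: Linearization.}
For fixed $k\ge0$ and $m\ge k$, write $\Phi=\Sigma h$ and $\Phi_{j+k}=\Sigma h_k$ on $U_8$. We claim that
\[
\|h\|_{L^2(U_8)}\le C\Lambda,\qquad\|h_k\|_{C^3(U_8)}\le C_k\Lambda,\qquad\|h-h_k\|_{L^2(U_8)}\le C2^{-k/2}\Lambda .
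\]
The first bound follows by comparing $\Phi$ and $\Sigma$ with $\Sigma_{\hat B}$. For the second, compare $\Phi_{j-1}$ with $\Sigma_{\hat B}$ and apply Lemma \ref{glue} to $u_j,\dots,u_{j+k}$. For the third, note that $\Phi_{j+k}^{-1}\Phi$ has $L^2(U_5)$ norm at most $C\gamma_{B'}$ in each chart $B'\in\B_{j+k}$. Passing to the chart $B$ dilates its values by $\delta_{2^{-k}}$. So its $L^2(U_8)$ norm is at most $C2^{-k}\Gamma_{B,j+k}\le C2^{-k/2}\Lambda$.

We may thus assume that $h_k/\Lambda\to\psi_k$ in $C^2_{loc}(U_8)$ and $h/\Lambda\to\psi$ in $L^2_{loc}(U_8)$, with $\psi_k\to\psi$ in $L^2$ as $k\to\infty$. By \eqref{modelslope} we may also assume that $\Delta_M/\Lambda\to\Delta$ and that $(S_\Sigma-M)/\Lambda$ converges to a polynomial $\Xi$.

Put $Y\cdot V=\pr_\vv[Y,V]$ and $(\nabla\psi)Y=Y\psi+Y\cdot\psi$, where $Y\psi$ is the left invariant derivative on $\W$. By Lemma \ref{calc}(iii), $(S_{j+k}-M)/\Lambda$ converges in $C^1_{loc}$ to $\sigma_k=\Xi+\nabla\psi_k$. As $k\to\infty$, $\sigma_k$ converges in distributions to $\sigma=\Xi+\nabla\psi$. Dividing Lemma \ref{calc}(i) by $\Lambda$ and passing to the two limits, we get
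\begin{equation}\label{linMC}
\sigma[Y,Y']=Y(\sigma Y')-Y'(\sigma Y)+Y\cdot\sigma Y'-Y'\cdot\sigma Y+\Delta(Y,Y').
\end{equation}

\emph{Step 2: For $X\in\w_1$, the distribution $\sigma X$ is a constant in $\vv_1$.}
On $B(8)$ we have
\[
a_{j+k}=N_J-\sum_{j+k<i\le J}n_i+\sum_{i\le j+k}\rho_i .
\]
Test this identity with $\zeta_l$. The first term contributes $o(\Lambda)$ by \eqref{vanish}, and the first sum at most $C_l2^{-k/2}\Lambda$ by \eqref{tails}. The term $\rho_i$ contributes at most $C_l2^{i-j}\Gamma_{B,i}$ if $i\le j$. If $i\ge1$ it also contributes at most $C_l\ve\Gamma_{B,i}$, by \eqref{quad} and because $T_i$ misses $B(8)$. Hence the last sum contributes at most $C_{l,k}(\ve^{1/2}+2^{-j/2})\Lambda=o(\Lambda)$. Letting $m\to\infty$ and then $k\to\infty$, we see that the first layer of $\sigma X$ annihilates every $\zeta_l$. It is therefore constant.

In a chart $B'\in\B_{j+k}$, the higher layers of $S_{j+k}X$ are $O(\gamma_{B'})$. Passing to the chart $B$ multiplies the $i$-th layer by $2^{-k(i-1)}$. So the higher layers of $\sigma_kX$ have $L^2$ norm at most $C2^{-k/2}$, and those of $\sigma X$ vanish.

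\emph{Step 3: $\sigma$ is constant and graded.}
The form $\Delta$ maps $\w_1\times\w_i$ into $\vv_{i+1}$. Since $[\w_1,\w_i]=\w_{i+1}$, the claim follows from Step 2 and \eqref{linMC} by induction on $i$. In particular $\nabla\psi=\sigma-\Xi$ is smooth, and hence so is $\psi$.

\emph{Step 4: A better model.}
Put $v'=v\,(\Lambda\psi(0))$, $M'=M+\Lambda\sigma$ and $\Sigma'=\Sigma_{v',M'}$. For constant $\sigma$, equation \eqref{linMC} says exactly that $\Delta_{M'}=o(\Lambda)$. By \eqref{modelslope}, $(S_{\Sigma'}-M)/\Lambda\to\sigma$.

Write $\Sigma'=\Sigma h'$. Then $h'/\Lambda$ converges to a polynomial $\psi'$ with $\psi'(0)=\psi(0)$, and Lemma \ref{calc}(iii) gives $\Xi+\nabla\psi'=\sigma$. So $\psi-\psi'$ solves a homogeneous linear differential equation along every curve in the connected set $U_8$, and it vanishes at $0$. Thus $\psi=\psi'$, and
\[
\beta_B\le C\|h-h'\|_{L^2(U_7)}+|\Delta_{M'}|=o(\Lambda).
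\]
This contradicts $\beta_B>\eta\Lambda$.
\end{proof}

\begin{teo}\label{square}
If $\W$ is a Carnot subgroup, there is $\ve_0>0$ such that \eqref{cone} with $\ve\le\ve_0$ implies
\[
\sum_{j\ge0}\sum_{B\in\B_j}\gamma_B^2r_j^Q\le C\ve^2 .
\]
\end{teo}

\begin{proof}
Fix $\eta$, to be chosen below, and let $m$ be given by Proposition \ref{local}. Let $\ve$ be small in terms of $m$.

We first bound the contribution of the charts to which the proposition does not apply. Those with $j<m$ or $J-m<j\le J$ have $\sum r_j^Q\le Cm$. Next let $B\in\B_j$, $j\ge m$, and suppose that $\chi_{j+m}(\kappa_B(w))<1$ for some $w\in U_8$. Then $\kappa_B(w)$ lies in no set $B'(4)$ with $B'\in\B_{j+m}$, while the sets $B'(3)$ cover $O_{j+m+2}$. Hence $\kappa_B(wU_{2^{-m-1}})$ is contained in $B(9)\setminus O_{j+m+2}$. Also $B(9)\subset O_{j-2}$. So these charts satisfy
\[
\sum r_j^Q\le C_m\sum_{j\ge m}\mu(O_{j-2}\setminus O_{j+m+2})\le C_m .
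\]
Altogether the excluded charts contribute at most $C_m\ve^2$ to $\sum\beta_B^2r_j^Q$.

By \eqref{orth} and duality we have Bessel's inequality
\[
\sum_j\sum_{B\in\B_j}r_j^Q\Big|\int N_J^B\zeta_l\Big|^2\le C_l\|N_J\|_2^2 .
\]
Moreover $Z\le C\ve^2+C\sum_{j\le J}\sum_{\B_j}\beta_B^2r_j^Q$. Proposition \ref{local}, Lemma \ref{energy} and \eqref{sumLambda} now give
\[
Z\le C_m\ve^2+C_m\ve^{1/2}(Z+Z^{3/4})+C\eta^2Z ,
\]
where the last constant does not depend on $m$. We choose first $\eta$ and then $\ve_0$ small. Young's inequality yields $Z\le C\ve^2$, uniformly in $J$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}[Proof of (i)]
Take $\ve=\ve_0$ as in Theorem \ref{square}, decreasing it if needed in Step 3.

\emph{Step 1: Reduction to compact graphs.}
Using a countable basis of $\W$, we cover the graph over $\{\lip(\phi,\cdot)<\ve\}$ by countably many sets $K'\subseteq\gr_\phi$ of diameter at most $1$ with the following property. There is an open set $O\supset\pi(K')$ such that
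\begin{equation}\label{conephi}
p^{-1}q\in\K_\ve\qquad\text{for all }p\in K'\text{ and }q\in\gr_\phi\cap\pi^{-1}(O).
\end{equation}
The closure $K$ of $K'$ satisfies \eqref{cone}. It suffices to prove differentiability at almost every $x\in\pi(K')$. For such an $x$, let $p=x\phi(x)$ and choose $B_j\in\B_j$ with centre within distance $r_j$ of $p$.

\emph{Step 2: The sequence $a_j(x)$ converges for almost every $x$.}
We now define $\Lambda_B$ with $J=\infty$. By Theorem \ref{square} and \eqref{sumLambda}, the function $\sum_B\Lambda_B^2\mathbf 1_{B(9)}$ is integrable. So $\sum_j\Lambda_{B_j}^2<\infty$ for almost every $x$. Since $\gamma_{B_j}\le\Lambda_{B_j}$ and $x\notin T_j$ for $j\ge1$, estimate \eqref{quad} shows that $\sum_j\rho_j(x)$ converges.

By \eqref{orth}, $N_J$ converges in $L^2$ to a function $N$. Fix $\zeta\in C_c^\infty(U_1)$ with integral $1$. By \eqref{tails},
\[
\Big|N_j(x)-\int N^{B_j}\zeta\Big|\le C\Lambda_{B_j}\to0 .
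\]
The sets $\kappa_{(p,r)}(U_1)$, $p\in K$, have measure $r^Q\mu(U_1)$ and shrink to $\pi(p)$. By Lemma \ref{charts}(i) and \eqref{trans}, if two of them meet, then the smaller lies in a fixed enlargement of the larger. The Vitali covering lemma and the Lebesgue differentiation theorem therefore hold for these sets at points of $\pi(K)$. Hence $\int N^{B_j}\zeta\to N(x)$ for almost every $x$, and $a_j(x)=N_j(x)+\sum_{i\le j}\rho_i(x)$ converges.

\emph{Step 3: The tangent subgroup.}
We have $\Delta_{M_{B_j}}\to0$ and $M_{B_j}|_{\w_1}-a_j(x)\to0$. So the graphs of the limit points of $(M_{B_j})$ are complements of $\V$ which all have the same first layer. They are close to $\W$, hence generated by their first layer, because surjectivity of the brackets is an open condition. Thus $(M_{B_j})$ converges. Let $\T$ be the graph of its limit.

\emph{Step 4: Differentiability.}
We may also assume that $x$ is a density point of $\pi(K)$ for the sets used in Step 2. The same then holds with $\pi(K')$ dense in $\pi(K)$, so $K'$ and $K$ have the same blow-ups. Let $q_k\in\gr_\phi\setminus\{p\}$ with $\pi(q_k)\to x$. Choose $j=j(k)\to\infty$ such that $\hat q_k=\delta_{1/r_j}(p^{-1}q_k)$ satisfies $1/2\le\|\pi(\hat q_k)\|<1$. By \eqref{conephi} these points are bounded. It suffices to show that every limit point $\hat q$ of $(\hat q_k)$ lies in $\T$.

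Along a subsequence, the models $\Sigma_{B_j}$ converge in the charts $(p,r_j)$ to a coset $g\T$. Since $\beta_{B_j}\to0$, the section $\Phi$ converges in $L^2(U_2)$ to the same coset. The projection of $K$ fills $U_2$ in measure in the limit. Hence there are $p_k\in K'$ whose rescalings converge to the point $\hat p\in g\T$ with $\pi(\hat p)=\pi(\hat q)$. By \eqref{conephi}, $\hat p^{-1}\hat q\in\K_\ve\cap\V=\{0\}$, so $\hat q\in g\T$. The same argument with $p$ in place of $q_k$ gives $0\in g\T$. Therefore $\hat q\in\T$.
\end{proof}

\begin{proof}[Proof of (ii)]
There are $i\ge2$ and a nonzero linear form $\lambda$ on $\w$ which vanishes on $[\w,\w]$ and on every layer except $\w_i$. It is a group homomorphism, and $|\lambda(w)|\le C\|w\|^i$. The function $f(t)=\sum_k2^{-k/i}\cos(2^kt)$ is $1/i$-H\"older. By Hardy's theorem \cite{Ha}, there is no $t$ at which $f(t+h)-f(t)=o(|h|^{1/i})$.

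For small $c>0$, the map $\phi(w)=(0,cf(\lambda(w)))$ is intrinsic $\ve$-Lipschitz. Take $Y\in\w_i$ with $\lambda(Y)=1$. Increments in the direction $Y$ show that a tangent subgroup $\T$ at any point must contain $(\pm Y,t)$ for some $t\ne0$. As $\T$ is graded, it then contains $(0,t)$. So it is not a complement of $\V\times\R$.
\end{proof}

\begin{rem}
If $\V$ is horizontal, then $\Delta_M=0$ for every graded $M$, and $\beta_B$ is the $L^2$ distance from cosets of complements of $\V$. Theorem \ref{square} is then a strong geometric lemma with exponent $2$, in every step and codimension, for graphs with small constant over Carnot subgroups.
\end{rem}

\section{Failure of Rademacher Theorem for large Lipschitz constants}

\subsection{The group}

Let $N=50$ and $I=\{\pm1,\pm2,\pm3\}$. Consider the Euclidean spaces
\[
W=\bigoplus_{i\in I}H_i,\quad H_i=\R^N,\qquad\qquad V=\bigoplus_{i\in I}V_i,\quad V_i=\R^2 .
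\]
The letters $e,e'$ denote the twelve standard basis vectors of $V$. We write $e^*$ for the dual covector of $e$, and $i(e)$ for the index with $e\in V_{i(e)}$.

Put $F=\R^{36N}$. The $N\times N$ matrices of rank at most $4$ form a cone of codimension $(N-4)^2\ge36N$. So there is a linear surjection $\Pi_0:\R^N\otimes\R^N\to F$ whose transpose takes no nonzero value in this cone. A matrix annihilating $E\otimes E'$, where $E,E'\subset\R^N$ have codimension two, has rank at most $4$. Hence
\begin{equation}\label{onto}
\Pi_0(E\otimes E')=F\qquad\text{for all such }E,E' ,
\end{equation}
and by compactness there are right inverses with a uniform bound.

Define $\Pi:\Lambda^2W^*\to F$ to be $\Pi_0$ on each of the three blocks $H_l^*\wedge H_{-l}^*$, $l=1,2,3$, and zero on the other blocks. Let
\[
\mathcal C=\Big\{\sum_ee^*\wedge\lambda_e:\lambda_e\in H^*_{i(e)}\Big\},\qquad\mathcal Z=\Big\{\Pi\Big(\sum_e\alpha_e\wedge\lambda_e\Big):\alpha_e\in W^*,\ \lambda_e\in H^*_{i(e)}\Big\}.
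\]
The space $\mathcal C$ has dimension $12N$. Only the $H^*_{-i(e)}$ component of $\alpha_e$ matters in $\mathcal Z$, so $\mathcal Z$ is a semialgebraic cone of dimension at most $24N$. A generic linear injection $\jmath:\mathcal C\to F$ therefore satisfies $\jmath(\mathcal C)\cap\mathcal Z=\{0\}$. Fix one and set
\[
\Omega=\{\sigma+c:\ \sigma\in\Lambda^2W^*,\ c\in\mathcal C,\ \Pi\sigma=\jmath c\}\subset\Lambda^2(W\oplus V)^*.
\]
Let $\G$ be the Carnot group of step two with $\g_1=W\oplus V$, $\g_2=\Omega^*$ and $\langle\omega,[X,Y]\rangle=\omega(X,Y)$. All forms in $\Omega$ vanish on $V\times V$, so $\V=V$ is a horizontal subgroup.

For $a\in\Hom(W,V)$ write $a_e=e^*\circ a$ and $X_a=X+aX$. The complements of $\V$ are the subgroups $\W_a=\{X_a:X\in W\}\oplus\g_2$. We put $\W=\W_0$.

\begin{proof}[Proof of Theorem \ref{main2}(i)]
We must show that no nonzero $\omega=\sigma+c\in\Omega$ vanishes on the first layer of $\W_a$. Write $c=\sum e^*\wedge\lambda_e$. If $\omega$ vanishes there, then $\sigma=-\sum a_e\wedge\lambda_e$. So $\jmath c=\Pi\sigma\in\mathcal Z$, which forces $c=0$ and then $\sigma=0$.
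\end{proof}

Let $\varphi:\W_a\to V$ be smooth and $p\in\G$. The formula for $\vartheta$ in Section \ref{sec2} shows that the graph $p\cdot\{w\varphi(w):w\in\W_a\}$, viewed as a section over $\W$, has horizontal slope
\begin{equation}\label{slope2}
X\mapsto aX+X_a\varphi+[\varphi,X]\varphi .
\end{equation}
Here $X_a$ and $[\varphi,X]\in\g_2$ act as left invariant derivatives on $\W_a$. Our slopes will lie in the linear space
\[
\A=\{a\in\Hom(W,V):\ a_e=0\text{ on }H_{-i(e)}\text{ for every }e\},
\]
with the Euclidean norm. The next lemma gives oscillations that leave $|a|$ unchanged at first order, and that increase or decrease it, as we wish, at second order.

\begin{lemma}\label{wave}
There are $R,C>0$ with the following property. For each $a\in\A$ with $R\le|a|\le3R$ and each sign $\pm$, there is a smooth $\psi:\W_a\to V$ such that, setting $G_1X=X_a\psi$ and $G_2X=[\psi,X]\psi$:
\begin{enumerate}[label=(\roman*)]
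\item $\psi$ and its left invariant first derivatives are bounded by $C$;
\item $G_1,G_2$ take values in $\A$, and $\langle a,G_1\rangle=0$;
\item as $\rho\to0$, the functions $(|G_1|^2+2\langle a,G_2\rangle)\circ\delta_{1/\rho}$ converge weakly to a constant $\mathfrak m$ with $\pm\mathfrak m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\A$ is the sum of $60$ orthogonal blocks. So there are $e$, an index $j\ne-i(e)$ and a unit covector $\lambda\in H_j^*$ with $\langle a_e,\lambda\rangle\ge|a|/8$. Choose $e'\ne e$ with $i(e')=j$, and choose $l\in\{1,2,3\}$ different from $|i(e)|$ and $|j|$.

By \eqref{onto} there is a nonzero form $\sigma=\sum_{h=1}^k\xi_h\wedge\eta_h$ with $\Pi\sigma=\jmath(e'^*\wedge\lambda)$, where $k\le N$ and the covectors $\xi_h\in H_l^*$, $\eta_h\in H_{-l}^*$ are orthogonal to $a_e$ and $a_{e'}$. By the singular value decomposition, we may take these covectors linearly independent and bounded independently of $a$. Since $a\in\A$, we have $\Pi(a_{e'}\wedge\lambda)=0$. Therefore
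\[
\omega=\sigma+(e'^*-a_{e'})\wedge\lambda\in\Omega,\qquad\omega(X_a,Y_a)=\sigma(X,Y).
\]
It follows that $\Theta(X_a+T)=(\xi(X),\eta(X),\langle\omega,T\rangle)$, for $T\in\g_2$, is a surjective homogeneous homomorphism from $\W_a$ onto the Heisenberg group $\he^k$.

For each $k\le N$ fix a smooth function $f$ on $\he^k$, invariant under left translations by a lattice, whose central derivative $f_t$ has mean square $1$. Set
\[
\psi=(f\,e\pm f_t\,e')\circ\Theta .
\]
The only nonzero rows of $G_1$ are those of $e$ and $e'$, and they are combinations of the $\xi_h$ and $\eta_h$. Hence $G_1\in\A$, $\langle a,G_1\rangle=0$ and $|G_1|^2\le C_0$, with $C_0$ independent of $a$. Next, $\omega(\psi,X)=\pm f_t\,\lambda(X)$, so
\[
G_2=(\pm f_t^2\,e+f_tf_{tt}\,e')\otimes\lambda\in\A ,
\]
where we omit the composition with $\Theta$. The function $f_tf_{tt}$ has mean zero. Thus (iii) holds with
\[
\mathfrak m=\operatorname{mean}(|G_1|^2)\pm2\langle a_e,\lambda\rangle
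\]
if we choose $R=4(C_0+1)$. Finally $|\omega|$ is bounded for $|a|\le3R$, which gives (i).
\end{proof}

\subsection{The graph}

Fix $L$ such that $\W_a\subset\K_{L-2}$ whenever $|a|\le3R$. We call a section over $\W$ \emph{admissible} if it is smooth and intrinsic $L'$-Lipschitz for some $L'<L$.

\begin{lemma}\label{step}
There is $b_*>0$ with the following property. Let $\Phi$ be admissible, and let $O\subset\W$ be a bounded open set on which $a_\Phi\in\A$ and $R\le|a_\Phi|\le3R$. Let $|b|\le b_*$ and $\delta>0$.

Then there are an admissible section $\Phi'$ and finitely many disjoint open \emph{cells} $c\subset O$ with $\mu(O\setminus\bigcup c)\le\delta$. We have $\Phi'=\Phi$ outside a compact subset of $O$, and $|\phi'-\phi|\le\delta$. Each cell comes with $p_c\in\G$, $r_c\in(0,\delta)$ and $a_c\in\A$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|a_\Phi-a_c|\le\delta$ on $c$;
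\item on $c$ we have $a_{\Phi'}\in\A$ and $\big||a_{\Phi'}|^2-|a_c|^2\big|\le C|b|$, and the average of $|a_{\Phi'}|^2-|a_c|^2$ over $c$ is within $C|b|^{3/2}+\delta$ of $b$;
\item $\Phi'(c)=\{p_c\,w\,\varphi_c(w):w\in\W_{a_c},\ \|w\|<r_c\}$, with $|\varphi_c|\le\delta r_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Modification in one ball.}
Fix a small $\tau>0$ and smooth cutoffs $\chi,\chi'$ on $\G$ with values in $[0,1]$. We take $\chi=1$ on $\{\|\cdot\|\le1-3\tau\}$ with support in $\{\|\cdot\|<1-2\tau\}$, and $\chi'=1$ on $\{\|\cdot\|\le1-2\tau\}$ with support in $\{\|\cdot\|<1-\tau\}$.

Let $p\in\Phi(O)$, and let $a$ be the horizontal slope at $p$. The image of $\Phi$ is $p\cdot\{w\varphi(w):w\in\W_a\}$, where $\varphi$ is smooth. Near $0$ it satisfies $\varphi=O(\|w\|^2)$ and $X_a\varphi=O(\|w\|)$. Take $\psi$ from Lemma \ref{wave} with the sign of $b$, and put $s=\sqrt{b/\mathfrak m}\le\sqrt{|b|}$. We replace $\varphi$ by
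\[
\varphi'=(1-\chi'\circ\delta_{1/r})\,\varphi+s\rho r\,(\chi\circ\delta_{1/r})\,\psi\circ\delta_{1/(\rho r)} .
\]
Here $\rho$ is chosen small depending on $p,\tau,\delta,b,\Phi$, and then $r$ may be any sufficiently small number.

The cell $c$ is the projection of the part $\|w\|<r_c=(1-3\tau)r$ of the graph, and we set $p_c=p$, $a_c=a$. Properties (i) and (iii) are clear. By \eqref{slope2}, the new horizontal slope on $c$ is exactly
\[
a+(sG_1+s^2G_2)\circ\delta_{1/(\rho r)}\in\A .
\]
Its squared norm is $|a|^2+s^2(|G_1|^2+2\langle a,G_2\rangle)\circ\delta_{1/(\rho r)}+O(s^3)$. The map $w\mapsto\pi(pw)$ takes the Haar measure of $\W_a$ to a multiple of $\mu$. So (ii) follows from Lemma \ref{wave} for small $\rho$.

\emph{Step 2: Covering.}
By the cone condition, $\Phi_\#\mu$ is Ahlfors regular on the graph of $\Phi$. Vitali's covering theorem \cite[Theorem 1.6]{He} gives finitely many disjoint closed balls of the graph, with centres $p$ and radii $r$ as in Step 1, which lie in $\Phi(O)$ and cover almost all of its measure. We perform the modification in each of them. For small $r$, the modified points lie within distance $(1-\tau/2)r$ of $p$, and the cell occupies a fraction $1-O(\tau)$ of the ball. If $\tau$ is small, the cells therefore cover $O$ up to measure $\delta$.

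\emph{Step 3: $\Phi'$ is admissible.}
A point in one of the balls is moved along $\V$ by at most $C\rho r$. Let $q,q'$ be points of the old graph that do not lie in the same ball. Then each of them is moved by at most $C\rho\tau^{-1}d(q,q')$, with $\rho$ the parameter of its ball. If all the $\rho$ are small, such pairs still satisfy the cone condition with a common constant less than $L$.

Now consider two points $q=pw\varphi'(w)$ and $q'=pw'\varphi'(w')$ over the same ball. Put $s_*=\sqrt{b_*}$ and $\ell=\rho r$. On the region $\|w\|\le Cr$, for unit vectors $X\in W$ and $T\in\g_2$, we have
\[
|\varphi'|\le Cs_*\ell,\qquad|X_a\varphi'|\le Cs_*,\qquad|T\varphi'|\le Cs_*/\ell .
\]
Write $q^{-1}q'=y\,v$, where $y=X_a+T\in\W_a$ and $v=\varphi'(w')-\varphi'(w)$. Then $w^{-1}w'=X_a+T+[\varphi'(w),X]$. Moving first horizontally and then vertically, we find
\[
|v|\le Cs_*|X|+Cs_*\min\{\ell,\ |T|/\ell+|X|\}\le Cs_*\|y\| .
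\]
Since $y\in\K_{L-2}$, we get $q^{-1}q'\in\K_{L-1}$ provided $b_*$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(ii)]
We make the squared norm of the slope follow the divergent sequence
\[
b_n=R^2(4+\sin\log n),\qquad n\ge n_0,
\]
where $n_0$ is large. Note that $|b_{n+1}-b_n|\le R^2/n$.

\emph{Step 1: The iteration.}
Start from the section with image $\W_a$, where $a\in\A$ and $|a|^2=b_{n_0}$, and from a bounded open set $O$ of measure $1$. Lemma \ref{step}, with $b=b_{n_0+1}-b_{n_0}$ and $\delta=n_0^{-2}$, gives a section $\Phi_{n_0}$ and a family of cells $\mathcal F_{n_0}$. Set $y_{n_0}=0$ on $O$.

Suppose that $\Phi_n$, $\mathcal F_n$ and a function $y_n$ are given, with $y_n=|a_c|^2-b_n$ on each $c\in\mathcal F_n$. Call $c$ \emph{active} if $|y_n|\le R^2$ on $c$. By Lemma \ref{step}(ii), the slope of $\Phi_n$ on an active cell lies in $\A$ and has norm in $[R,3R]$. We apply Lemma \ref{step} successively in each active cell $c$, with $b=b_{n+2}-b_{n+1}$. We take $\delta$ smaller than $n^{-2}\mu(c)$, and smaller than $2^{-n}r_{c'}$ for all cells $c'$ of generation at most $n$.

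This defines $\Phi_{n+1}$ and $\mathcal F_{n+1}$. Put $y_{n+1}=|a_{c'}|^2-b_{n+1}$ on each $c'\in\mathcal F_{n+1}$, and $y_{n+1}=y_n$ elsewhere. The sections $\Phi_n$ converge uniformly to the graph of an intrinsic $L$-Lipschitz map $\phi$, and
\begin{equation}\label{tail}
|\phi-\phi_n|\le2^{1-n}r_c\qquad\text{for every }c\in\mathcal F_n .
\end{equation}

\emph{Step 2: The slopes diverge on a set of positive measure.}
By properties (i) and (ii) of Lemma \ref{step},
\[
|y_{n+1}-y_n|\le\frac Cn,\qquad\Big|\int_c(y_{n+1}-y_n)\,d\mu\Big|\le Cn^{-3/2}\mu(c)\quad\text{for }c\in\mathcal F_n .
\]
Consider the filtration on $O$ generated by the cells. For this filtration, $(y_n)$ is the sum of a martingale with $L^2$ norm at most $Cn_0^{-1/2}$ and of a process bounded by $Cn_0^{-1/2}$. By Doob's inequality, $\sup_n|y_n|\le R^2/2$ outside a set of measure $C/n_0$. The parts left uncovered at the successive stages also have total measure at most $C/n_0$.

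So there is a set of measure at least $1-C/n_0>0$ whose points $x$ lie in a cell $c_n\in\mathcal F_n$ for every $n$ and satisfy $\big||a_{c_n}|^2-b_n\big|\le R^2/2$. The sequence $(b_n)$ accumulates at both $3R^2$ and $5R^2$. Hence $(a_{c_n})$ is bounded and does not converge.

\emph{Step 3: $\phi$ is not differentiable at such a point $x$.}
Let $p=x\phi(x)$, and suppose that $\phi$ is differentiable at $x$ with tangent subgroup $\T$. Take any subsequence along which $a_{c_n}\to a$. Passing to a further subsequence, the bounded sequence $\delta_{1/r_{c_n}}(p^{-1}p_{c_n})$ converges to some $g$. By Lemma \ref{step}(iii) and \eqref{tail}, every point of
\[
g\cdot\{w\in\W_a:\|w\|<1\}
\]
is a limit of points of $\delta_{1/r_{c_n}}(p^{-1}\gr_\phi)$. This set must therefore lie in $\T$, and so $\T=\W_a$. Thus $(a_{c_n})$ has only one limit point, which contradicts Step 2.
\end{proof}

\begin{rem}
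Applying Lemma \ref{wave} requires $|a|\ge R$. This is the point at which the drift $2\langle a,G_2\rangle$ can outweigh the variance $|G_1|^2$. Lemma \ref{energy} expresses the opposite inequality for small slopes. For the splitting of this section, the supremum of the constants $L$ for which all intrinsic $L$-Lipschitz maps are differentiable almost everywhere is thus positive and finite.
\end{rem}

\end{document}
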